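\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Ex}[Th]{Examples}
\newtheorem{Rem}[Th]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\db}{\bar\partial}
\newcommand{\fin}{\hfill$\Box$\medskip}

\begin{document}
\title{On numerically anticanonical divisors with flat normal bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a smooth compact K\"ahler hypersurface $Y$ with numerically trivial normal bundle in a complex manifold. The theorems of Arnold and Ueda describe its neighbourhoods under a Diophantine condition. We show that when $Y$ is numerically anticanonical, the line bundle $[Y]$ is unitary flat near $Y$, without any arithmetic condition. The same holds for anticanonical cycles of rational curves with unitary flat normal bundle. Hence the plane blown up at \emph{any} nine points of a smooth cubic has semipositive anticanonical bundle. This finishes the classification of compact K\"ahler surfaces with nonnegative Ricci curvature.
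\end{abstract}

\tableofcontents

\section{Introduction}

A holomorphic line bundle is called semipositive if it has a smooth hermitian metric with curvature $\ge 0$, and unitary flat if it has one with curvature $0$. By Yau's theorem \cite{Y}, a compact K\"ahler manifold carries a K\"ahler metric with ${\rm Ric}\ge 0$ exactly when $-K$ is semipositive. Then $-K$ is nef, but the converse is false \cite{DPS1}. Already for surfaces it is a problem to decide which nef anticanonical bundles are semipositive, and the difficulty lies in one classical family \cite{DPS2,De}. Blow up $\PP^2$ at nine points of a smooth cubic. The strict transform $C$ of the cubic is an anticanonical curve of the resulting surface $S$, and its normal bundle $N$ can be any point of ${\rm Pic}^0(C)$.

\medskip\noindent
{\bf Question 1} (Demailly, Peternell \& Schneider): Is $-K_S$ always semipositive?

\medskip\noindent
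{\bf Question 2} (a case of a problem of Hartshorne \cite[Ch.~VI]{H}, see \cite{N}): Can $S\setminus C$ be Stein?

\medskip
If $N$ is torsion, $S$ is elliptic and both questions are easy. If $N$ is Diophantine, i.e. $-\log{\rm dist}(N^k,\mathcal O_C)=O(\log k)$, theorems of Arnold \cite{A} and Ueda \cite{U1} show that $[C]$ is unitary flat near $C$, and Brunella \cite{B} deduced that $-K_S$ is semipositive. Koike proved that this flatness is also necessary \cite{K3,K4}. The remaining bundles $N$ form a residual set. For an arbitrary embedding of an elliptic curve an arithmetic condition is really needed, as an example of Ueda shows \cite{U1}. As far as we know, both questions have stayed open for Liouville normal bundles; see \cite{De,K2}.

We state our hypothesis using a notion from Dloussky \cite{D}: a \emph{numerically anticanonical} divisor, that is a section of $-mK$ twisted by a flat line bundle. In class VII$_0^+$ it produces a global spherical shell. Here it removes the small denominators. In section 2 we obtain, in every dimension (see theorem \ref{smooth}),

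\begin{Th}\label{A}
Let $Y$ be a smooth compact connected K\"ahler hypersurface of a complex manifold $X$, whose normal bundle has vanishing real Chern class. Suppose that near $Y$
$$mK_X+F+q[Y]=0,$$
with $F$ unitary flat, $m\ge1$, $q\in\Z$ and $q/m\notin\{2,3,4,\ldots\}$. Then $[Y]$ is unitary flat on a neighbourhood of $Y$.
\end{Th}

For each excluded value of $q/m$ there is a counterexample (\ref{hopf}). Section 3 deals with the singular curves to which a smooth cubic first degenerates.

\begin{Th}\label{B}
Let $D$ be a cycle of rational curves in a complex surface, such that $K+[D]$ is trivial near $D$ and $[D]_{|D}$ is unitary flat. Then $[D]$ is unitary flat on a neighbourhood of $D$.
\end{Th}

Under a Diophantine condition this is due to Koike \cite{K1}. Non-unitary normal bundles are studied in \cite{U2,K1}. In section 4 we draw the global consequences. The first one answers both questions.

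\begin{Cor}\label{C}
Let $S$ be the blow-up of $\PP^2$ at any nine points of a smooth cubic. Then $-K_S$ is semipositive, and $C$ has a basis of neighbourhoods with real analytic Levi-flat boundary. The surface $S\setminus C$ is never Stein. If $N$ is not torsion, all holomorphic functions on $S\setminus C$ are constant.
\end{Cor}

\begin{Th}\label{E}
A compact complex surface admits a K\"ahler metric with ${\rm Ric}\ge0$ if and only if it is one of the following:
\begin{itemize}
\item a torus, a hyperelliptic surface, a K3 surface or an Enriques surface;
\item a ruled surface $\PP(E)$ over an elliptic curve, with $E$ polystable;
\item a rational surface with $-K$ semiample;
\item a rational surface with $K^2=0$ having an anticanonical divisor which is either a smooth elliptic curve, or a cycle of rational curves with unitary flat normal bundle.
\end{itemize}
\end{Th}

What is new in this list is that the \emph{whole} last class occurs.

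The proof of theorem \ref{A} rests on the following observation. Ueda's method solves an equation $\db u=\varphi$ with values in $N^{-k}$ for every $k$, and the inverse of $\db$ is large when $N^k$ is almost trivial. The twisted volume form lets us write the right hand side as $\partial\psi$. The operator $\psi\mapsto u$ has norm at most $1$ for all unitary flat bundles at once.

\begin{Rem}{\rm We use the following words.\\
1) An effective divisor $D$ with compact support has a {\bf flat neighbourhood} if $[D]$ is unitary flat near its support. Equivalently, $D$ has local holomorphic equations $\xi_j$ whose quotients are constants of modulus one.\\
2) A {\bf cycle of rational curves} is reduced; it may be an irreducible rational curve with one node.\\
3) A {\bf flat frame} of a unitary flat line bundle is a local holomorphic section of norm one. Forms with values in such a bundle are always written in flat frames, so that $d$, $\partial$ and $\db$ act on them as usual.}
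\end{Rem}

\noindent{\bf Borrowed tools}: That a volume form makes obstructions $\partial$-exact is the mechanism of the Bogomolov--Tian--Todorov theorem \cite{Ti,To}. Liu, Rao \& Yang \cite{LRY} used the $L^2$ bound for $\db^*G\partial$ to prove convergence in that setting. Smooth trivializations which are holomorphic in the transverse direction come from Clemens \cite{Cl}. For elliptic curves, the formal link between the canonical bundle and Ueda's obstructions goes back to Neeman \cite{N}. The invariant of section 3 is the action integral of mechanics.

\section{Flat line bundles and neighbourhoods of smooth divisors}

In this section $X$ has dimension $n+1\ge2$, and $Y\subset X$ is a smooth compact connected hypersurface with a fixed K\"ahler metric. Its normal bundle $N$ satisfies $c_1(N)=0$ in $H^2(Y,\mathbb R)$. By the $\partial\db$-lemma, $N$ is unitary flat. We write $w$, or $\xi$, for the fibre coordinate of $N$ in a flat frame. A form on $N$ is \emph{horizontal} if it involves only differentials of functions on $Y$.

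\subsection{The twisted volume form}

\begin{Def}
We call $Y$ {\bf numerically anticanonical of order $\nu$} if near $Y$ we have $mK_X+F+q[Y]=0$, with $F$ unitary flat, $m\geq 1$ and $\nu=q/m$. We put $\mu=1-\nu$.
\end{Def}

This is a local and unitary form of the definition in \cite{D}. Flat frames of $F$ give local meromorphic sections of $mK_X$ with divisor $-qY$, and their quotients are constants of modulus one. Taking $m$-th roots, we get a multivalued holomorphic volume form $\Omega$ on a punctured neighbourhood of $Y$. Two branches of $\Omega$ differ by a constant of modulus one. In coordinates $(t,z_1,\ldots,z_n)$ with $Y=\{t=0\}$,
\begin{equation}\label{local}
\Omega=t^{\mu}h\,\frac{dt}{t}\wedge dz_1\wedge\cdots\wedge dz_n,
\end{equation}
where $h$ is holomorphic and nowhere zero.

\begin{Lem}\label{tube}
There is a smooth diffeomorphism $\Phi$ from a neighbourhood of the zero section of $N$ onto a neighbourhood of $Y$, which is holomorphic on each fibre and induces the identity on $Y$ and on its normal bundle.
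\end{Lem}
Proof: Cover $Y$ by finitely many holomorphic charts $\kappa_j$ of $X$, and let $(\rho_j)$ be a subordinate partition of unity on $Y$. For $y\in Y$ and $x\in X$ close to $y$, put
$$e_y(x)=\sum_j\rho_j(y)\,(d_y\kappa_j)^{-1}\bigl(\kappa_j(x)-\kappa_j(y)\bigr)\in T_yX.$$
This map is smooth in $(y,x)$ and holomorphic in $x$. It sends $y$ to $0$ and its differential there is the identity. Choose a smooth $\C$-linear splitting $\sigma:N\to TX_{|Y}$, and set $\Phi(v)=e_y^{-1}(\sigma v)$ for small $v\in N_y$. The inverse function theorem gives the assertion.\fin

\begin{Lem}\label{normal}
Suppose that $Y$ is numerically anticanonical of order $\nu\notin\{2,3,\ldots\}$. Then there are a unitary flat line bundle $L$ on $Y$, a nowhere vanishing holomorphic $n$-form $\omega$ with values in $L$, and smooth $n$-forms $\gamma_k$ with values in $L\otimes N^{-k}$, such that
\begin{equation}\label{prim}
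\Phi^*\Omega=w^\mu\frac{dw}{w}\wedge\omega+d\Bigl(w^\mu\sum_{k\ge1}\gamma_kw^k\Bigr).
\end{equation}
The series converges with all its derivatives on some disc bundle $\{|w|\le R\}$.
\end{Lem}
Proof: 1) We use (\ref{local}). The functions $t\circ\Phi$, $z_i\circ\Phi$ and $h\circ\Phi$ are smooth, and holomorphic in $w$. Moreover $t\circ\Phi=wu$ with $u\ne0$. The restriction $u_0$ of $u$ to $w=0$ is the value of $dt$ on a flat frame of $N$, so it is holomorphic. Hence
$$\Phi^*\Omega=w^\mu\sum_{k\ge0}w^k\Bigl(\frac{dw}{w}\wedge\alpha_k+\beta_k\Bigr),$$
where $\alpha_k$ and $\beta_k$ are local forms on $Y$ of degrees $n$ and $n+1$. The first terms are
$$\alpha_0=u_0^\mu\, h_{|Y}\,dz_1\wedge\cdots\wedge dz_n,\qquad \beta_0=d\log u_0\wedge\alpha_0=0.$$
Over a small ball of $Y$ the form $w^{-\mu}\Phi^*\Omega$ has a single-valued branch. Over the intersection of two balls, the chosen branches differ by a constant of modulus one. These constants are a cocycle, which defines $L$. Then $\alpha_k$ and $\beta_k$ are global forms with values in $L\otimes N^{-k}$.

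2) Since $d\Omega=0$, we have $(\mu+k)\beta_k=d\alpha_k$. The hypothesis on $\nu$ says that $\mu+k\neq0$ for all $k\ge1$. So (\ref{prim}) holds with $\omega=\alpha_0$ and $\gamma_k=\alpha_k/(\mu+k)$. Convergence follows from Cauchy's inequalities in $w$.\fin

\subsection{Estimates independent of the flat line bundle}

Let $M$ be any unitary flat line bundle on $Y$. On forms with values in $M$ the K\"ahler identities hold. Thus $\Delta=\Delta_{\db}=\Delta_\partial=\frac12\Delta_d$ commutes with $\partial$, $\db$ and their adjoints. Let $G$ be its Green operator and
$$T=\db^*G\partial .$$
Fix an integer $s$ with $2s>n+2$, and put $\|u\|=\|(1+\Delta)^su\|_{L^2}$ on the Sobolev space $H^{2s}$.

\begin{Lem}\label{est}
1) $\|Tu\|\le\|u\|$ for every $M$.\\
2) There is a constant $c_0$, independent of the unitary flat bundles in which $u$ and $v$ take their values, such that $\|u\|_{C^2}\le c_0\|u\|$ and $\|u\wedge v\|\le c_0\|u\|\,\|v\|$.\\
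3) The forms of lemma \ref{normal} satisfy $\|\gamma_k\|=O(R^{-k})$.
\end{Lem}
Proof: 1) Both $\|\partial u\|_{L^2}^2$ and $\|\db^*u\|_{L^2}^2$ are at most $(\Delta u,u)$. Therefore $\partial G^{1/2}$ and $\db^*G^{1/2}$ have norm $\le1$ on $L^2$. Their composition is $T$, which commutes with $\Delta$.

2) Fix finitely many balls $U'_j\Subset U_j$ such that the $U'_j$ cover $Y$. In a flat frame over $U_j$, the elliptic operator $(1+\Delta)^s$ does not depend on $M$. We also have $\|u\|_{L^2}\le\|u\|$. By the interior elliptic estimate, $\|u\|$ is therefore equivalent to $\sum_j\|u\|_{H^{2s}(U'_j)}$, with constants independent of $M$. Now apply the Sobolev embedding and multiplication theorems on the balls $U_j'$.

3) This follows from the same equivalence of norms and the convergence on $\{|w|\le R\}$.\fin

We multiply the norm by $c_0$, so that from now on $\|u\wedge v\|\le\|u\|\,\|v\|$.

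\subsection{Existence of a flat neighbourhood}

\begin{Th}\label{smooth}
If $Y$ is numerically anticanonical of order $\nu\notin\{2,3,\ldots\}$, then $Y$ has a flat neighbourhood.
\end{Th}
Proof: 1) {\bf Change of the fibre coordinate.} We look for a substitution
$$w=\xi e^{g},\qquad g=\sum_{k\ge1}g_k\xi^k,$$
where $g_k$ is a section of $N^{-k}$. Thus $g$ is a function on $N$. Let $\Psi(y,\xi)=\Phi(y,\xi e^g)$. Put $E(g)=(e^{\mu g}-1)/\mu$ if $\mu\ne0$, and $E(g)=g$ if $\mu=0$. In both cases
$$w^\mu\frac{dw}{w}=\xi^\mu\frac{d\xi}{\xi}+d\bigl(\xi^\mu E(g)\bigr).$$
As $d\omega=0$, formula (\ref{prim}) becomes
\begin{equation}\label{new}
\Psi^*\Omega=\xi^\mu\frac{d\xi}{\xi}\wedge\omega+d(\xi^\mu\Theta),
\end{equation}
where
$$\Theta=E(g)\,\omega+H(g),\qquad H(g)=\sum_{k\ge1}\gamma_k\xi^ke^{(\mu+k)g}.$$
Write $\Theta=\sum_{k\ge1}\Theta_k\xi^k$, where $\Theta_k$ is an $n$-form on $Y$ with values in $L\otimes N^{-k}$. Our aim is to make every $\Theta_k$ closed. For this we impose the equations
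\begin{equation}\label{gauge}
\Theta_k^{n,0}=-T\,\Theta_k^{n-1,1}\qquad(k\ge1).
\end{equation}

2) {\bf Solution of (\ref{gauge}).} For series $u=\sum u_k\xi^k$ of the above kinds, with coefficients in $H^{2s}$, put $\|u\|_\e=\sum\|u_k\|\e^k$. These norms are complete and submultiplicative. By lemma \ref{est}, the operator $T$ applied to each coefficient has norm $\le1$. The projections on types, and the division of $(n,0)$-forms by $\omega$, are bounded independently of $\e$. The system (\ref{gauge}) reads
\begin{equation}\label{fix}
g=\bigl(g-E(g)\bigr)-\frac{H(g)^{n,0}+T\,H(g)^{n-1,1}}{\omega}.
\end{equation}
On the ball $\|g\|_\e\le\delta\le1$, the term $g-E(g)$ has norm $O(\delta^2)$ and Lipschitz constant $O(\delta)$. On the same ball, the $k$-th term of $H(g)$ has norm at most $\|\gamma_k\|\e^ke^{|\mu+k|}$, and its Lipschitz constant is at most $|\mu+k|$ times this bound. By lemma \ref{est} 3), $H$ therefore has norm and Lipschitz constant $O(\e)$.

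Choose first $\delta$ and then $\e$ small. The right hand side of (\ref{fix}) is then a contraction of the ball; let $g$ be its fixed point. The coefficient of $\xi^k$ on the right involves only $g_1,\ldots,g_{k-1}$, so all the $g_k$ and $\Theta_k$ are smooth. The function $g$ is of class $C^2$ on $\{|\xi|<\e\}$, is holomorphic in $\xi$, and vanishes for $\xi=0$. Hence $\Psi$ is a $C^2$ diffeomorphism near the zero section, and the computation of 1) is valid.

3) {\bf\boldmath The forms $\Theta_k$ are closed.} By (\ref{new}),
$$\xi^{-\mu}\Psi^*\Omega=\frac{d\xi}{\xi}\wedge A+B,$$
$$A=\omega+\sum_{k\geq1}(\mu+k)\Theta_k\xi^k,\qquad B=\sum_{k\geq1}d\Theta_k\,\xi^k.$$
Suppose that $B\ne0$, and let $k$ be the least index with $d\Theta_k\ne0$.

We claim that $d\Theta_k$ is of type $(n,1)$. Fix $y\in Y$ and a small $\xi\ne0$. By (\ref{local}), the form $\xi^{-\mu}\Psi^*\Omega$ at $(y,\xi)$ is a product $\theta_0\wedge\cdots\wedge\theta_n$ of covectors which do not involve $d\bar\xi$. Since $A\neq0$, we may choose the factors so that $\theta_1,\ldots,\theta_n$ are horizontal and $\theta_0=d\xi/\xi+\eta$, with $\eta$ horizontal. Then
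$$A=\theta_1\wedge\cdots\wedge\theta_n,\qquad B=\eta\wedge A.$$
So $B$ belongs to the $n$-dimensional space $\Lambda^1\wedge A$, where $\Lambda^1=T_y^*Y\otimes_{\mathbb R}\C$. As $\xi\to0$, the decomposable form $A$ tends to $\omega\ne0$, and this space tends to $\Lambda^1\wedge\omega=\Lambda^{n,1}$. Since $d\Theta_k=\lim\xi^{-k}B$, the claim follows.

Let $P=\db\db^*G$ be the orthogonal projection on the image of $\db$. The form $d\Theta_k$ is exact and of pure type. So it is $\db$-closed and orthogonal to harmonic forms, whence $P\,d\Theta_k=d\Theta_k$. On the other hand, the claim and (\ref{gauge}) give
$$d\Theta_k=\db\Theta_k^{n,0}+\partial\Theta_k^{n-1,1}=(1-P)\,\partial\Theta_k^{n-1,1},$$
whence $P\,d\Theta_k=0$. This is a contradiction, so $B=0$.

4) {\bf Conclusion.} We now have $d\xi\wedge\Psi^*\Omega=0$. Since $\Omega$ is a nonzero form of type $(n+1,0)$, this means that the local function $\xi\circ\Psi^{-1}$ is holomorphic outside $Y$. It is of class $C^2$, so it is holomorphic everywhere. It vanishes exactly on $Y$, with nonzero differential. A change of flat frame multiplies it by a constant of modulus one. These functions are the required equations of $Y$.\fin

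\begin{Ex}\label{hopf}{\rm
1) For $p\ge1$ and $0<|\alpha|<1$, consider the Hopf surface of the contraction
$$(z_1,z_2)\mapsto(\alpha^pz_1+z_2^p,\ \alpha z_2).$$
Its only curve is the elliptic curve $Y=\{z_2=0\}$ (see \cite{D}). The form $z_2^{-p-1}dz_1\wedge dz_2$ is invariant. So $Y$ is numerically anticanonical of order $p+1$, and $N^p$ is trivial by adjunction. If $Y$ had a flat neighbourhood, the $p$-th powers of its local equations would give a holomorphic function near $Y$ with compact fibres, which is impossible. Thus every excluded order gives a counterexample.\\
2) On the same surface $[Y]$ is flat with holonomy $\alpha$, so $K+[Y]=-p[Y]$ is flat too. Hence the bundle $F$ in theorem \ref{A} has to be \emph{unitary} flat. This is automatic for a flat line bundle defined on a whole compact K\"ahler manifold.}
\end{Ex}

\section{Surfaces with an anticanonical cycle of rational curves}

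Let $D=\sum_{j\in\Z/r}D_j$ be as in theorem \ref{B}, and let $\Omega$ be a meromorphic $2$-form near $D$ with divisor $-D$. We may suppose $r\ge3$. Indeed, the hypotheses lift to a connected cyclic triple covering of a neighbourhood of $D$. A flat metric upstairs descends after averaging its logarithm over the covering group. Since $D\cdot D_j=0$, we then have $D_j^2=-2$.

\subsection{Coordinates along the cycle}

The curve $D_j$ contracts to a rational singularity, so a line bundle of degree $0$ on $D_j$ is trivial near $D_j$. Hence there is a meromorphic function $z_j$ near $D_j$ with divisor $D_{j-1}-D_{j+1}$. It restricts to a coordinate on $D_j$. For a small $\rho<1$, the functions
$$x=z_{j+1},\qquad y=1/z_j$$
are coordinates on a neighbourhood of a closed bidisc $P_j=\{|x|,|y|\le\rho\}$ centred at $D_j\cap D_{j+1}$. The rest of $D_j$ is the annulus $A_j=\{\rho\le|z_j|\le1/\rho\}$.

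The residue of $\Omega$ on $D_j$ is a multiple of $dz_j/z_j$, and comparison at the nodes shows that the factor does not depend on $j$. We normalize it to $1$. Then near $P_j$
\begin{equation}\label{node}
\Omega=\frac{dy}{y}\wedge\frac{dx}{x}+d\tau,
\end{equation}
where $\tau$ is a holomorphic $1$-form.

Let $e_j$ be a flat frame of $[-D]$ on $D_j$. At the node, $e_{j+1}=t_je_j$ with $|t_j|=1$. Choose an equation $w$ of $D$ near $D_j$ which induces $e_j$. Near $A_j$ we have $\Omega=h\,\frac{dw}{w}\wedge\frac{dz_j}{z_j}$ with $h(z_j,0)=1$. The function $w_j=w\exp\int_0^w(h-1)\frac{dw}{w}$ still induces $e_j$, and near $A_j$
\begin{equation}\label{darboux}
\Omega=\frac{dw_j}{w_j}\wedge\frac{dz_j}{z_j}.
\end{equation}
Near $P_j$ choose an equation $v=xy\,e^{f(x,y)}$ of $D$ which induces $e_j$ on $D_j$ and $t_j^{-1}e_{j+1}$ on $D_{j+1}$. We use $(x,v)$ as coordinates near the circle $\Gamma'=\{|x|=\rho,\,y=0\}$, and $(y,v)$ near the circle $\Gamma''=\{x=0,\,|y|=\rho\}$. Then
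$$\begin{array}{lll}
y=\eta'(x,v),&w_{j+1}=t_j\,v\,e^{\psi'(x,v)}&\mbox{near }\Gamma',\\[2pt]
x=\eta''(y,v),&w_j=v\,e^{\psi''(y,v)}&\mbox{near }\Gamma'',
\end{array}$$
where $\eta',\eta'',\psi',\psi''$ are holomorphic and vanish for $v=0$.

\subsection{The period lemma}

Let $\mathcal W$ be the Banach algebra of series
$$u(s,\xi)=\sum_{k\in\Z,\ l\ge0}u_{kl}s^k\xi^l,\qquad\|u\|=\sum|u_{kl}|\rho^k\e^l<\infty .$$
Let $\Pi_+$, $\Pi_0$, $\Pi_-$ be the projections on the terms with $k>0$, $k=0$, $k<0$. Let $\mathcal U$ be the set of triples
$$(a,b,c)\in\Pi_+\mathcal W\times\Pi_+\mathcal W\times\Pi_0\mathcal W$$
whose three members have norm $\le1$. For $|\xi|\le\e$, such a triple defines a curve
$$L_\xi=\bigl\{v=\xi\exp\bigl(c(\xi)+a(x,\xi)+b(y,\xi)\bigr)\bigr\}\subset P_j .$$

\begin{Lem}\label{bord}
For $\e$ small there are maps $R',R'':\mathcal U\to\mathcal W$, with norms and Lipschitz constants $O(\e)$, such that $L_\xi\cap\partial P_j$ consists of the two circles
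$$\begin{array}{lll}
\gamma':&|x|=\rho,&w_{j+1}=t_j\,\xi\exp\bigl((c+a+R')(x,\xi)\bigr),\\[2pt]
\gamma'':&|y|=\rho,&w_j=\xi\exp\bigl((c+b+R'')(y,\xi)\bigr).
\end{array}$$
\end{Lem}
Proof: Fix $x$ with $|x|=\rho$. By Rouch\'e's theorem the equation of $L_\xi$ has a single root $y$ in the disc, and this root is simple. We find it in the form $v=\xi e^{c+a+\sigma}$, where
\begin{equation}\label{sigma}
\sigma=b\bigl(\eta'(x,\xi e^{c+a+\sigma}),\xi\bigr).
\end{equation}
Expand $\eta'$ and $\psi'$ in powers of $v$. Cauchy's inequalities show that the maps $\phi\mapsto\eta'(x,\xi e^\phi)$ and $\phi\mapsto\psi'(x,\xi e^\phi)$ have norms and Lipschitz constants $O(\e)$ on the ball $\|\phi\|\le3$ of $\mathcal W$. Moreover, for $b\in\Pi_+\mathcal W$ and $\|u\|,\|\tilde u\|\le\rho/2$,
$$\|b(u,\xi)\|\le\|b\|\,\frac{\|u\|}{\rho},\qquad\|b(u,\xi)-b(\tilde u,\xi)\|\le\|b\|\,\frac{\|u-\tilde u\|}{\rho}.$$
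So (\ref{sigma}) is a contraction in $\sigma$ on the unit ball. Its solution has norm $O(\e)$, and Lipschitz constant $O(\e)$ with respect to $(a,b,c)$. Put $R'=\sigma+\psi'(x,\xi e^{c+a+\sigma})$. The circle $\gamma''$ is treated in the same way.\fin

So far the volume form has played no real role. It enters through the next identity.

\begin{Lem}[Period lemma]\label{period}
$\Pi_0R'=\Pi_0R''$ on $\mathcal U$.
\end{Lem}
Proof: By continuity we may suppose that $a,b,c$ are polynomials. Fix $\xi\ne0$ and a value of $\log\xi$. Orient $\gamma',\Gamma'$ by $\arg x$, and $\gamma'',\Gamma''$ by $\arg z_j=-\arg y$. Then $\partial L_\xi=\gamma'-\gamma''$.

1) On $L_\xi$ the function $\ell=\log\xi+c+a+b-f$ is a single-valued logarithm of $xy$. The holomorphic form $\ell\,dx/x+\tau$ is closed on the curve $L_\xi$. Also $\ell\,dx/x-\ell\,dz_j/z_j=\ell\,d\ell$ is exact there. Stokes' formula gives
\begin{equation}\label{stokes}
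\int_{\gamma'}\Bigl(\ell\,\frac{dx}{x}+\tau\Bigr)=\int_{\gamma''}\Bigl(\ell\,\frac{dz_j}{z_j}+\tau\Bigr).
\end{equation}

2) Consider the holomorphic forms
$$\lambda'=(f+\psi')\frac{dx}{x}-\tau\ \mbox{ near }\Gamma',\qquad\lambda''=(f+\psi'')\frac{dz_j}{z_j}-\tau\ \mbox{ near }\Gamma''.$$
The functions $f+\psi'$ and $f+\psi''$ are logarithms of $w_{j+1}/(t_jxy)$ and $w_j/(xy)$. So (\ref{node}) and (\ref{darboux}) show that both forms are closed. Their periods on $\gamma'$ and $\gamma''$ may therefore be computed on $\Gamma'$ and $\Gamma''$. On these circles $\psi'$ and $\psi''$ vanish, while $f$ and $\tau$ extend holomorphically to the coordinate discs. Hence
$$\int_{\gamma'}\lambda'=2\pi i\,f(0,0)=\int_{\gamma''}\lambda''.$$

3) Adding this equality to (\ref{stokes}), we get
$$\int_{\gamma'}(\ell+f+\psi')\frac{dx}{x}=\int_{\gamma''}(\ell+f+\psi'')\frac{dz_j}{z_j}.$$
The left hand side is $2\pi i(\log\xi+c+\Pi_0R')$, and the right hand side is $2\pi i(\log\xi+c+\Pi_0R'')$.\fin

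\subsection{Matching along the annuli}

\begin{Th}\label{cycle}
The cycle $D$ has a flat neighbourhood.
\end{Th}
Proof: 1) Take one triple $(a_j,b_j,c_j)\in\mathcal U$ for each node, and let $R_j',R_j''$ be the corresponding series. The curves coming from the two ends of $A_j$ have boundaries $w_j=\xi\exp g_j^{\mp}(z_j,\xi)$, where
$$\begin{array}{ll}
g_j^-(z,\xi)=(c_{j-1}+a_{j-1}+R'_{j-1})(z,t_{j-1}^{-1}\xi)&\mbox{on }|z|=\rho,\\[2pt]
g_j^+(z,\xi)=(c_j+b_j+R''_j)(1/z,\xi)&\mbox{on }|z|=1/\rho.
\end{array}$$
We want $g_j^-$ and $g_j^+$ to be the same Laurent series in $z$. We impose
$$\begin{array}{rcl}
a_{j-1}(s,\xi)&=&\Pi_+\bigl[R''_j(1/s,t_{j-1}\xi)-R'_{j-1}(s,\xi)\bigr],\\[3pt]
b_j(s,\xi)&=&\Pi_+\bigl[R'_{j-1}(1/s,t_{j-1}^{-1}\xi)-R''_j(s,\xi)\bigr],\\[3pt]
c_j&=&-\Pi_0R''_j.
\end{array}$$
Since $\rho<1$, the operation $u\mapsto\Pi_+[u(1/s,\xi)]$, performed on the coefficients, has norm $\le1$ on $\mathcal W$. Since $|t_j|=1$, the rotations of $\xi$ are isometries. By lemma \ref{bord}, the right hand sides define a contraction of $\mathcal U^r$ for $\e$ small. We take its fixed point.

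2) The first two equations say that $g_j^-$ and $g_j^+$ have the same coefficient of $z^k$ for every $k\ne0$. The third says that the coefficient of $z^0$ in $g_j^+$ vanishes. By the period lemma,
$$c_{j-1}+\Pi_0R'_{j-1}=c_{j-1}+\Pi_0R''_{j-1}=0,$$
so the coefficient of $z^0$ in $g_j^-$ vanishes as well. Thus $g_j^\pm$ are the boundary values of one function $g_j(z,\xi)$, which is continuous on $A_j\times\{|\xi|\le\e\}$ and holomorphic inside.

3) At points close enough to $D$, Rouch\'e's theorem shows that the equations
$$w_j=\xi\,e^{g_j(z_j,\xi)}\ \mbox{ over }A_j,\qquad v=\xi\,e^{c_j(\xi)+a_j(x,\xi)+b_j(y,\xi)}\ \mbox{ in }P_j$$
each have exactly one solution $\xi$ with $|\xi|<\e$. Call these solutions $\xi_j$ and $\hat\xi_j$. They are continuous, holomorphic in the interior of their domains, and equal to $w_j$ and $v$ up to nonvanishing factors. Their domains cover a neighbourhood of $D$ and meet along the real hypersurfaces $|y|=\rho$ and $|x|=\rho$. By 2), we have $\hat\xi_j=\xi_j$ on the first one and $t_j\hat\xi_j=\xi_{j+1}$ on the second one. By Morera's theorem these functions continue one another holomorphically across the hypersurfaces. We obtain local equations of $D$ whose quotients are constants of modulus one.\fin

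\section{On classification of K\"ahler surfaces with nonnegative Ricci curvature}

\subsection{Flat neighbourhoods and semipositive metrics}

The following argument is Brunella's \cite{B}; we include it since it is short.

\begin{Lem}\label{glue}
If an effective divisor $D$ of a compact manifold has a flat neighbourhood, then $[D]$ is semipositive.
\end{Lem}
Proof: Let $W$ be a neighbourhood of $D$ near whose closure the local equations $\xi_j$ are defined. The function $h=-\log|\xi_j|^2$ is well defined and pluriharmonic on $W\setminus D$. Choose a smooth convex function $\chi$ which is constant for $t\le1+\max_{\partial W}h$ and equal to $t$ for large $t$. Give the canonical section of $[D]$ the squared norm $e^{-\chi(h)}$ on $W$, extended by a constant outside $W$. This metric is smooth, and its curvature $\chi''(h)\,i\partial h\wedge\db h$ is $\ge0$.\fin

\begin{Cor}\label{ricci}
Let $X$ be a compact K\"ahler manifold of any dimension. Suppose that $-mK_X$ has the same real Chern class as $\sum q_iY_i$, where the $Y_i$ are disjoint smooth connected hypersurfaces whose normal bundles have vanishing real Chern class, $m,q_i>0$ and $q_i/m\notin\{2,3,\ldots\}$. Then every K\"ahler class of $X$ contains a metric with ${\rm Ric}\ge0$.
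\end{Cor}
Proof: The bundle $mK_X+\sum q_i[Y_i]$ is unitary flat because $X$ is K\"ahler. By theorem \ref{smooth} and lemma \ref{glue}, $-K_X$ is semipositive. By \cite{Y}, every smooth closed real $(1,1)$-form in $2\pi c_1(X)$ is the Ricci form of a metric in any given K\"ahler class.\fin

\noindent Proof of (\ref{C}): The curve $C$ is anticanonical and $C^2=0$. So theorem \ref{smooth} applies with $\nu=1$, and $-K_S=[C]$ is semipositive by lemma \ref{glue}. For small $\e$ the hypersurface $\Sigma=\{|\xi_j|=\e\}$ is compact and real analytic, and it is foliated by the curves $\xi_j={\rm const}$. A strictly plurisubharmonic function on $S\setminus C$ would attain a maximum on one of these leaves. Hence $S\setminus C$ is not Stein.

The map $\Psi$ identifies the foliated manifold $\Sigma$ with the flat circle bundle of $N$. If $N$ is not torsion, all leaves are dense. A holomorphic function on $S\setminus C$ is constant on the leaf through a maximum of its modulus on $\Sigma$. So it is constant on $\Sigma$, and therefore everywhere.\fin

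We also need a converse of lemma \ref{glue} for divisors which may be singular and non-reduced. The method is that of Brunella and Koike \cite{B,K3,K4}.

\begin{Prop}\label{converse}
Let $S$ be a rational surface and $D=\sum m_iD_i$ a nonzero effective divisor with connected support and $D^2=0$. Suppose that $[D]$ is semipositive but not semiample. Then $D$ has a flat neighbourhood, and its support is not simply connected.
\end{Prop}
Proof: 1) Since $D$ is nef, $D\cdot D_i=0$ for all $i$. Let $W$ be a neighbourhood which retracts by deformation onto the support of $D$. Then $W\setminus D$ contains no compact curve. Indeed, such a curve $Z$ would be homologous to a combination of the $D_i$, so that $Z^2=Z\cdot D=0$. By the Hodge index theorem and the rationality of $S$, some positive multiples of $Z$ and $D$ would be linearly equivalent. As they are disjoint, $[D]$ would be semiample.

2) Let $s$ be the canonical section of $[D]$, and put $\varphi=-\log\|s\|^2$ for a semipositive metric. The form $\theta=dd^c\varphi\ge0$ extends smoothly to $S$. Since $D^2=0$, we have $\theta^2=0$ at every point. On a log resolution, $\varphi$ is locally $-\sum n_i\log|x_i|^2$ plus a smooth function, so $\varphi$ has no critical point near $D$. Hence for large $t$ the levels $\Sigma_t=\{\varphi=t\}$ are smooth, compact, connected and contained in $W$. By Stokes' formula,
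$$\int_{\Sigma_t}d^c\varphi\wedge\theta=\int_{\varphi\le t}\theta^2=0 .$$
The first integrand is nonnegative, so $\theta$ vanishes on the complex tangent lines of $\Sigma_t$. Being semipositive, it has the form $\theta=u\,d\varphi\wedge d^c\varphi$ with $u$ smooth.

3) It follows that $d^c\varphi$ restricts to a closed nonsingular $1$-form on $\Sigma_t$. The leaves of such a form are all compact or all dense. Here they are complex curves, so they are dense by 1). From $d\theta=0$ we get $du\wedge d\varphi\wedge d^c\varphi=0$. Thus $u$ is constant on the leaves, and therefore $u=u(\varphi)$. Solve $\chi''+u\chi'=0$ with $\chi'>0$. Then $h=\chi(\varphi)$ is pluriharmonic on a punctured neighbourhood of $D$.

4) The function $-h$ is bounded above near $D$, so it extends as a plurisubharmonic function. Then $dd^c(-h)$ is the current of integration on a divisor $\sum a_iD_i$ with real $a_i\ge0$. This divisor has degree $0$ on every $D_i$. By Zariski's lemma it equals $aD$ for some $a\ge0$. If $a=0$, then $h$ extends as a nonconstant pluriharmonic function with a maximum on $D$, which is impossible. So $a>0$, and a multiple of $h$ defines a flat metric on $[D]$ near $D$.

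If the support of $D$ were simply connected, $D$ would have a global equation on a neighbourhood. The nearby level curves would be compact, contrary to 1).\fin

\subsection{The list of surfaces}

Proof of (\ref{E}): 1) The listed surfaces have the required metrics. Those of the first class are K\"ahler with $c_1=0$ in real cohomology, hence Ricci-flat. A polystable bundle on a curve is projectively unitary flat, so those of the second class are quotients of $\C\times\PP^1$ by holomorphic isometries. In the third class $-K$ is semiample, hence semipositive. In the fourth class $-K$ is semipositive by theorems \ref{smooth} and \ref{cycle} and lemma \ref{glue}. In these last two cases we conclude by Yau's theorem.

2) Conversely, let $S$ be K\"ahler with ${\rm Ric}\ge0$. Then $-K$ is semipositive and $K^2\ge0$. We use the Enriques--Kodaira classification \cite{BHPV}. If the Ricci form vanishes, $S$ is in the first class. Otherwise $K$ has negative degree and all plurigenera vanish, so $S$ is rational or birationally ruled.

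If $S$ is not rational, the inequality $K^2\ge0$ forces $S=\PP(E)$ over an elliptic curve. An unstable $E$ gives a section $Z$ with $-K\cdot Z=Z^2<0$, which is excluded. A semistable $E$ which is not polystable is, up to a twist, the non-split extension of $\mathcal O$ by $\mathcal O$. For this surface $-K$ is not semipositive, by \cite[Example 1.7]{DPS1}. So $S$ is in the second class.

3) Let $S$ be rational, with $-K$ not semiample. By the base point free theorem, $K^2=0$. By Riemann--Roch there is a divisor $D=\sum m_iD_i$ in $|-K|$. It is connected, since $H^1(S,\mathcal O(-D))=H^1(S,K)=0$. As $D$ is nef, $D\cdot D_i=K\cdot D_i=0$ for all $i$. Moreover $D$ is not a multiple of another divisor, because it has degree $1$ on an exceptional curve of the first kind.

A connected non-multiple divisor with these intersection numbers belongs to Kodaira's list of fibres (\cite[V.7]{BHPV}; see \cite{S} for this situation). So $D$ is a smooth elliptic curve, or a cycle of rational curves, or has simply connected support. Proposition \ref{converse} excludes the last case. It also shows that in the second case $[D]_{|D}$ is unitary flat. Hence $S$ is in the fourth class.\fin

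\begin{Rem}{\rm
Identify the smooth locus of a nodal cubic with the group $\C^*$, the unit being a flex, and blow up nine points $p_1,\ldots,p_9$ of it. The normal bundle of the strict transform is $(p_1\cdots p_9)^{\pm1}\in{\rm Pic}^0\simeq\C^*$. A semipositive metric on a bundle of degree $0$ on this curve is flat. So by theorem \ref{cycle}, $-K$ is semipositive if and only if $|p_1\cdots p_9|=1$.}
\end{Rem}

\end{document}
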